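# Recurrence and Brownian scaling for planar random walk in a weakly disordered environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour random walk on $\mathbb Z^2$ in an i.i.d. environment that is a small, centrally symmetric perturbation of simple random walk. We prove a quenched invariance principle and almost sure recurrence. Dimension two is critical for this model, and the disorder decays only logarithmically under renormalization. When the random drift is nondegenerate, the recurrence is itself borderline: the expected number of returns before distance $L$ is reached is $\exp((|\mathcal N|+o(1))\sqrt{2\log\log L})$ in law, with $\mathcal N$ standard normal.

## 1. Introduction

Let $\omega=(\omega_z)_{z\in\mathbb Z^2}$ be i.i.d. probability vectors on $\{\pm e_1,\pm e_2\}$, with law $\mathbb P$. Given $\omega$, let $P_y,E_y$ refer to the Markov chain $(X_n)$ that starts at $y$ and jumps from $z$ to $z+e$ with probability $\omega_z(e)$. We assume:

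* **(A)** $|\omega_0(e)-\frac14|\le\varepsilon$ for all $e$, almost surely.
* **(S)** $(\omega_0(e))_e$ and $(\omega_0(-e))_e$ have the same law.

In general this walk is neither reversible nor a martingale.

**Theorem 1.** *There is $\varepsilon_0>0$ such that, under (A) and (S) with $\varepsilon\le\varepsilon_0$, the following hold for $\mathbb P$-almost every $\omega$.*

1. *Under $P_0$, $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}$ converges in law to Brownian motion with a deterministic, positive definite covariance matrix.*
2. *The walk is recurrent.*

Let $b_\omega(z)=\sum_e e\,\omega_z(e)$ be the local drift and $\mathsf C$ its covariance matrix. Let $G_L$ be the $P_0$-expected number of visits to $0$ before the walk reaches distance $L$.

**Theorem 2.** *Assume in addition that every nonzero eigenvalue of $\mathsf C$ is at least $\varepsilon^{9/4}$.*

* *If $\mathsf C=0$, then $G_L\asymp\log L$ almost surely.*
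* *If $\mathsf C$ has rank one, then $G_L=(\log L)^{3/4+o(1)}$ almost surely.*
* *If $\mathsf C$ has rank two, then $\log G_L/\sqrt{2\log\log L}$ converges in law under $\mathbb P$ to $|\mathcal N|$.*

The rank one case includes $\omega_z(\pm e_1)=\frac14\pm\varepsilon\,\mathsf s_z$, $\omega_z(\pm e_2)=\frac14$, with independent fair signs $\mathsf s_z$. This settles, for small disorder, the planar question behind Problem 4 of Kalikow [10]. Its analogue in $d\ge3$ was settled for small disorder in [4, Remark 1.2].

### Previous results

In $d=1$ a symmetric random drift destroys diffusive behaviour (Sinai [13]). Derrida and Luck [8] and Fisher [9] predicted that two is the critical dimension and that weak isotropic disorder is marginally irrelevant there.

The rigorous perturbative theory has been confined to $d\ge3$. Bricmont and Kupiainen [6] proved the invariance principle for isotropic environments, and Sznitman and Zeitouni [14] proved it for diffusions. Bolthausen and Zeitouni [5] analysed exit laws and proved transience. Baur and Bolthausen [4] weakened isotropy to invariance under coordinate reflections, which is still stronger than (S). Baur [3] obtained an invariance principle in that setting when one coordinate is balanced.

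In $d=2$, the invariance principle and recurrence were known for balanced environments, that is, for $\mathsf C=0$ (Lawler [11]; see [15]). The planar zero–one law [16] and the recent preprints on the zero–one and ballisticity conjectures [12] concern directional transience, and do not decide recurrence or fluctuations under (S). The planar perturbative problem is posed as open in Baur's thesis [2]. There it is observed that the disorder does not contract at leading order and that third-order terms must be controlled. I know of no previous proof of either part of Theorem 1, even for isotropic environments.

### Method

We renormalize harmonic functions instead of exit laws. At each scale, smoothed harmonic functions of the walk nearly solve $(\Delta+A)u=0$, with $A$ a local random operator. Since the error is itself a local linear functional of $u$, it can be absorbed into $A$ at every step. This gives a polynomial recursion with errors of essentially fourth order (§2). The covariance $g$ of the effective drift then obeys
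$$\frac{dg}{d\log L}\approx\frac1{4\pi}\big((\operatorname{tr}g)\,g-3g^2\big)$$
(§3). Sections 4 and 5 control exit laws and traps. Sections 6 and 7 follow a point source through the scales.

Several ideas are borrowed. That one bad region heals, while two are improbable, is basic to [6, 5, 4]. Harmonic approximation as an induction hypothesis goes back to Avellaneda and Lin [1]. Our compactly supported propagator is in the spirit of [7]. For isotropic $g$, the formal flow is that of [8, 9].

### Conventions

Put $\mathscr Lu(z)=\sum_e\omega_z(e)(u(z+e)-u(z))$. We call $u$ *$\omega$-harmonic* in a planar set if $\mathscr Lu=0$ at its lattice points.

Lattice functions are extended to the plane by bilinear interpolation. If $\mathscr Lu\ge0$ in a bounded open set, the extension attains its maximum on the boundary. Indeed, it is constant on a horizontal or vertical segment through any interior maximum, so the lexicographically largest maximum point is not interior.

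We write $B(x,r)$ for an open disc, $B_r=B(0,r)$, $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm, and $h:\nabla^2=\sum h_{ij}\partial_i\partial_j$. Matrices carry the operator norm. A function used as an operator acts by convolution. The probability space is completed.

We fix $R=20$, then a large odd integer $\ell$, then a small $\eta>0$, and finally take $\varepsilon$ small. Constants $C,c$ are absolute, $C_\ell$ depends only on $\ell$, and constants in $O(\cdot)$ may depend on $\ell$ and $\eta$.

## 2. The renormalization step

### 2.1 Construction

Fix a smooth radial probability density $\rho$ supported in $B_1$. Let $S$ be convolution with $\ell^{-2}\rho(\cdot/\ell)$. Put $\Phi=-\frac1{2\pi}\log|\cdot|$ and $\Gamma=\Phi-S^2\Phi$. By Newton's theorem $\Gamma$ vanishes outside $B_{2\ell}$, and
$$w=S^2w-\Gamma\Delta w.\tag{2.1}$$

Let $L_0=\varepsilon^{-1/3}$ and $L_k=\ell^kL_0$. We shall define deterministic symmetric matrices $h_k$, and set
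$$T_k=\ell(I+h_k)^{1/2},\qquad M_0=L_0I,\qquad M_{k+1}=M_kT_k.$$
The point with *level $k$ coordinate* $x$ is $M_kx$. For a lattice function $u$ define
$$U_k=u\circ M_k,\qquad u_0=\rho*U_0,\qquad u_{k+1}=(Su_k)\circ T_k.$$
In this section we assume $|h_k|\le\eta$, which is verified in §3. Then $u_k=\sigma_k*U_k$, where $\sigma_k$ is an even probability density supported in $B_2$ whose derivatives of order at most four are bounded by $C$.

Starting from $A_0=0$, we construct random kernels $A_k(x,y)$, in level $k$ coordinates, with these properties:

* $|A_k|\le1$, $A_k1=0$, and $A_k(x,y)=0$ for $|x-y|>7$;
* $A_k(x,\cdot)$ depends only on the environment in $B(x,R)$;
* the construction commutes with lattice translations and with $z\mapsto-z$.

Let $\mathcal H_k(x)$ be the set of functions that are $\omega$-harmonic, with oscillation at most $1$, in the level $k$ disc $B(x,R)$. Define
$$D_k(x)=\sup_{u\in\mathcal H_k(x)}\big(|U_k-u_k|+|\Delta u_k|\big)(x)+\sup_y|A_k(x,y)|,$$
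$$F_k(x)=\sup_{u\in\mathcal H_k(x)}|(\Delta+A_k)u_k(x)|.$$
Both depend only on the environment in $B(x,R)$, and $F_k\le CD_k\le C$. With $m_k=\mathbb EA_k$, and $\langle\cdot\rangle_x$ the average over a period, set
$$h_k=\tfrac12\Big\langle\int m_k(x,y)(y-x)(y-x)^t\,dy\Big\rangle_x.$$

We now drop the index $k$ where possible. For continuous $\phi$, let $Q_x\phi$ be the lattice function that is $\omega$-harmonic in $B(x,R)$ and equals $\phi$ at all other lattice points. Put
$$\hat A\phi(x)=A\phi(x)-(\Delta+A)(Q_x\phi)_k(x).$$
This operator kills constants and has range $R+1$. The measure $(\hat A-A)(x,\cdot)$ has total variation at most $2F(x)$. If $u$ is $\omega$-harmonic in $B(x,R)$, then $u=Q_xU_k$, and therefore
$$|(\Delta+\hat A)u_k(x)|=\big|(\Delta+A)(Q_x(U_k-u_k))_k(x)\big|\le2F(x)\sup_{B(x,R+1)}|U_k-u_k|.\tag{2.2}$$

For a level $k+1$ point $x$, let $D_*,F_*$ be the suprema of $D_k,F_k$ on $B(Tx,15\ell)$. Put $N=1+A\Gamma+(A\Gamma)^2$, and define $\hat N$ in the same way from $\hat A$. Set
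$$A_{k+1}\phi(x)=1_{\{D_*\le\eta\}}\;\ell^2\big[S(\hat N\hat A-h:\nabla^2)S(\phi\circ T^{-1})\big](Tx).\tag{2.3}$$
The operator in brackets has range at most $6\ell+3(R+1)$, and $|A_{k+1}|\le C_\ell\eta\le1$. So the three properties persist. Removing the indicator and the hats changes the kernel by
$$O(F_*+D_*^4).\tag{2.4}$$

For any lattice function $u$, write $w=u_k$ and $\hat r=(\Delta+\hat A)w$. By (2.1), $\hat r=(1-\hat A\Gamma)\Delta w+\hat AS^2w$. Applying $S\hat N$ gives, when $D_*\le\eta$, the exact identity
$$(\Delta+A_{k+1})u_{k+1}(x)=\ell^2\big[S\hat N\hat r+S(\hat A\Gamma)^3\Delta w-h:\nabla^2S\Gamma\Delta w\big](Tx).\tag{2.5}$$

### 2.2 Estimates

**Lemma 2.1.** *For every environment, $D_0\le C\varepsilon^{2/3}$.*

*Proof.* Work in lattice units. Let $\Delta_1$ be the five-point Laplacian and $|\nabla u|$ the largest nearest-neighbour difference. Then $|\Delta_1u-4\mathscr Lu|\le C\varepsilon|\nabla u|$. The standard interior estimate is
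$$|\nabla u(z)|\le C\big(r^{-1}\operatorname{osc}_{B(z,r)}u+r\max_{B(z,r)}|\Delta_1u|\big).$$
Apply it in a disc of radius $15L_0$, with $r$ half the distance from $z$ to the boundary, and maximize $r|\nabla u(z)|$. Since $\varepsilon L_0$ is small, the gradient term on the right is absorbed. On the concentric disc of radius $10L_0$ this gives
$$|\nabla u|\le C\big(L_0^{-1}\operatorname{osc}u+L_0\max|\mathscr Lu|\big).\tag{2.6}$$

So $u\in\mathcal H_0(x)$ satisfies $|\Delta_1u|\le C\varepsilon/L_0$ there, and is within $C\varepsilon L_0$ of a $\Delta_1$-harmonic function $H$. In the interior, the differences of $H$ of order $j\le4$ are at most $CL_0^{-j}$. Smoothing $H$ by the centred tensor B-spline of degree five changes it by at most $CL_0^{-2}$. The result is annihilated by $\Delta_1$, so its Laplacian is at most $CL_0^{-4}$.

Hence $u$ is within $C(\varepsilon L_0+L_0^{-2})=C\varepsilon^{2/3}$ of a harmonic function on the disc of radius $2L_0$. The mean value property finishes the proof. ∎

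For the next lemma define
$$D_{**}=\sup\{D(z)\wedge D(z'):z,z'\in B(Tx,15\ell),\ |z-z'|\ge3R\},$$
$$Z=F_*+\|A\|_{L^2(B(Tx,\ell)\times\mathbb R^2)}.$$

**Lemma 2.2.** *For every environment,*
$$F_{k+1}(x)\le\ell^{-1}F_*+O(D_*^4+|h|D_*),\tag{2.7}$$
$$D_{k+1}(x)\le C\ell^{-1/2}D_*+O(D_{**}\wedge Z+D_{**}^2+|h|).\tag{2.8}$$

*Proof.* Take the level $k$ origin at $Tx$. Let $u\in\mathcal H_{k+1}(x)$, and write $U=U_k$, $w=u_k$, $v=Sw$. Then $u$ is $\omega$-harmonic, with oscillation at most $1$, in $B_{19\ell}$.

If $D_*\le\eta$, then (2.2) and (2.5) give
$$F_{k+1}(x)\le C_\ell(F_*D_*+D_*^4+|h|D_*),\tag{2.9}$$
which implies (2.7). If $D_*>\eta$, then (2.7) follows from $F_{k+1}\le C$.

Similarly, for (2.8) we may assume $D_{**}\le\eta$. There is a point $z_0$ such that $D\le D_{**}$ on $B_{15\ell}\setminus B(z_0,3R)$. We claim that if $z_0\in B_{5\ell}$, then
$$\Omega:=\operatorname{osc}_{B(z_0,6R)}U\le C/\ell.\tag{2.10}$$

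On the annulus $\mathcal A=\{3R<|z-z_0|<\ell\}$, the function $H=w+\Phi*(1_{\mathcal A}\Delta w)$ is harmonic, and $|U-H|\le C_\ell\eta\le1/\ell$. The holomorphic function $\partial_zH$ is bounded by $C(\Omega+1/\ell)$ at radius $4R$ and by $C/\ell$ at radius $\ell/2$. For $r=|z-z_0|\in[8R,\ell/4]$, its Laurent expansion gives
$$\Big|\partial_zH-\frac a{z-z_0}\Big|\le\frac C\ell+\frac{C\Omega}{r^2}.$$
The residue $a$ is real because $H$ is single valued, so it does not contribute to the tangential derivative. By the maximum principle for $U$,
$$\Omega\le\operatorname{osc}_{\partial B(z_0,r)}U\le Cr/\ell+C\Omega/r.$$
Taking $r$ to be a large absolute constant proves (2.10).

Wherever $z_0$ lies, it follows that on $B_{4\ell}$
$$|U-w|+|\Delta w|\le C\ell^{-1}D_*1_{B(z_0,3R)}+D_{**}.$$
We have $w-v=-(\Phi-S\Phi)*\Delta w$ and $\Delta v=S\Delta w$. So for $z\in B_{3\ell}$,
$$(|w-v|+\ell^2|\Delta v|)(z)\le C\int_{B(z,\ell)}\Big(1+\log\frac\ell{|z-z'|}\Big)|\Delta w(z')|\,dz'\le C\ell^{-1/2}D_*+C\ell^2D_{**}.$$
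At $z=0$ the integral is also at most $C_\ell Z$, because $|\Delta w|\le F+|Aw|$.

These bounds give $|U-v|\le C\ell^{-1/2}$ on $B_{3\ell}$. Since $|\nabla v|\le C/\ell$, we get $\operatorname{osc}_{B_R}U\le C\ell^{-1/2}$, and hence $|U-w|(0)\le C\ell^{-1/2}D_*$. Also $\Delta u_{k+1}(x)=\ell^2\Delta v(0)+O(|h|)$. This bounds the first part of $D_{k+1}(x)$.

The kernel $A_{k+1}(x,\cdot)$ vanishes unless $D_*\le\eta$. In that case its nonlinear terms are at most $C_\ell D_*^2\le D_*/\ell$, and the $h$ term is $O(|h|)$. Since $\hat A1=0$, the linear term is at most
$$C\ell^{-1}\int_{B_\ell}\|\hat A(z,\cdot)\|_{TV}\,dz\le(C\ell^{-1}D_*+C\ell D_{**})\wedge C_\ell Z.\qquad∎$$

For a random field put $[\![f]\!]_p=\sup_z\|\sup_{B(z,1)}|f|\|_p$. Define
$$\mathsf d_k=[\![D_k]\!]_{400},\qquad\mathsf f_k=[\![F_k]\!]_{100},\qquad\mathsf a_k=\sup_{x,y}\|A_k(x,y)\|_2.$$
Note that $|h_k|\le C\mathsf a_k\le C\mathsf d_k$. Let $\mathcal R$ be the linear part of (2.3) with $T=\ell I$:
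$$\mathcal RA(x,y)=\iint\rho(x-z/\ell)A(z,z')\rho(z'/\ell-y)\,dz\,dz'.$$

**Lemma 2.3.** *We have*
$$\mathsf d_{k+1}\le\tfrac14\mathsf d_k+O(\mathsf a_k+\mathsf f_k+\mathsf d_k^2),\qquad\mathsf f_{k+1}\le\tfrac14\mathsf f_k+O(\mathsf d_k^4+|h_k|\mathsf d_k),\tag{2.11}$$
$$\big\|\big(A_{k+1}-\mathcal R(N_kA_k-h_k:\nabla^2)\big)(x,y)\big\|_{100}=O\big(\mathsf f_k+\mathsf d_k^4+(1+|x|)|h_k|\mathsf d_k\big).\tag{2.12}$$

*Proof.* Taking the supremum over $x$ in a unit disc only enlarges the discs in Lemma 2.2 by $2\ell$. Covering by unit discs gives
$$\|D_*\|_{400}\le C\ell^{1/200}\mathsf d,\qquad\|F_*\|_{100}\le C\ell^{1/50}\mathsf f,\qquad\|Z\|_2=O(\mathsf a+\mathsf f).$$
Independence at separated points gives $\mathbb ED_{**}^{800}\le C\ell^4\mathsf d^{800}$. By Hölder's inequality, for some absolute $\vartheta\in(0,1)$,
$$\|D_{**}\wedge Z\|_{400}\le\|D_{**}\|_{800}^{1-\vartheta}\|Z\|_2^\vartheta.$$
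Lemma 2.2 and Young's inequality now give (2.11). Estimate (2.12) follows from (2.4) on replacing $T$ by $\ell I$ in a smooth kernel. ∎

## 3. The flow of the disorder

### 3.1 The linear map

Fix a lattice whose fundamental cell has diameter at most $1$. Let $\mathcal K_n$ be the space, with supremum norm, of bounded functions $\kappa(x_1,y_1;\dots;x_n,y_n)$ that

* are invariant under simultaneous translation of all points by this lattice;
* integrate to zero in each $y_i$;
* vanish unless all the points are within $10R$ of each other.

For $2\le n\le4$, the $n$th cumulant $\kappa_n$ of $A_k$ is of this kind. The map $\mathcal R$ acts on each pair of variables. For $\kappa\in\mathcal K_2$ put
$$\mathbf g(\kappa)=\Big\langle\int\kappa\;(y_1-x_1)(y_2-x_2)^t\,dy_1\,dx_2\,dy_2\Big\rangle_{x_1},\qquad g_k=\mathbf g(\kappa_2(A_k)).$$
Thus $g_k$ is the covariance per unit area of the *effective drift* $\int A_k(x,y)\,y\,dy$. In particular it is positive semidefinite.

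**Lemma 3.1.** *On $\mathcal K_n$, $n\le4$, we have $\|\mathcal R\kappa\|\le C\ell^{2-n}\|\kappa\|$. On $\mathcal K_2$ we have $\mathbf g(\mathcal R\kappa)=\mathbf g(\kappa)$, and $\|\mathcal R\kappa\|\le C\ell^{-1}\|\kappa\|$ if $\mathbf g(\kappa)=0$. Finally, $\|\mathcal R(m_k-h_k:\nabla^2)\|\le C\ell^{-1}\|m_k\|$.*

*Proof.* In the integral defining $\mathcal R\kappa$, Taylor expand all the factors $\rho$ around the first integration point $z_1$. This point ranges over an area $C\ell^2$. Each of the $n$ vanishing integrals gains a factor $\ell^{-1}$. This proves the first bound.

If $f$ is periodic with mean zero and $\phi$ is supported in a unit disc, then
$$\Big|\int f(z)\phi(z/\ell)\,dz\Big|\le C\|f\|_\infty\|\phi\|_{C^2}.\tag{3.1}$$
To see this, write $f=(1-\nu)^2f$, where $\nu$ is averaging over a translated fundamental cell, and move $(1-\nu)^2$ onto $\phi(\cdot/\ell)$.

If $\mathbf g(\kappa)=0$, then (3.1) applies to the Taylor term of order $\ell^{-2}$. For $m_k-h_k:\nabla^2$, it applies to the first-order term by (S), and to the second-order term by the definition of $h_k$. In both cases the remainder contributes a factor $C\ell^2\ell^{-3}$.

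Finally, $\mathcal R$ sends a drift field $b$ to $\ell(Sb)(\ell\,\cdot)$. In dimension two this preserves covariance per unit area. ∎

### 3.2 The nonlinear terms

Let $A$ be a centred kernel with cumulants $\kappa_n\in\mathcal K_n$. Expand the mean and cumulants of $A'=\mathcal R(A+A\Gamma A+A\Gamma A\Gamma A)$ multilinearly. Write each fourth moment as a sum over pairings plus $\kappa_4$. The result is
$$\begin{aligned}\mathbb EA'&=\mathsf Q_1(\kappa_2)+\text{a term of degree }3,\\ \kappa_2'&=\mathcal R\kappa_2+\mathsf Q_2(\kappa_3)+\mathsf Q_3(\kappa_2,\kappa_2)+\cdots,\\ \kappa_3'&=\mathcal R\kappa_3+\mathsf Q_4(\kappa_2,\kappa_2)+\cdots,\\ \kappa_4'&=\mathcal R\kappa_4+\text{terms of degree}\ge5.\end{aligned}\tag{3.2}$$
Degree means the number of factors $A$. The dots stand for terms linear in $\kappa_4$ and terms of degree at least five. The $\mathsf Q_i$ are fixed linear or bilinear maps. They are integrals over bounded regions against $\rho$ and $\Gamma$, so their norms are at most $C_\ell$.

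Let $\sigma$ be the radial probability density with Fourier transform $\hat\sigma(p)=\prod_{i\ge0}\hat\rho(\ell^{-i}p)$. Given $g\ge0$, let $b$ be an $\mathbb R^2$-valued Gaussian white noise with covariance matrix $g$, and put $\mathcal B=b\cdot\nabla$. Let $K_2(g)$ be the covariance of the kernel $\sigma\mathcal B\sigma$. It is linear in $g$, and $\mathbf g(K_2(g))=g$. Since $\ell b(\ell\,\cdot)$ has the law of $b$, we have $\mathcal RK_2(g)=K_2(g)$. Define
$$K_3(g)=\sum_{n\ge0}\mathcal R^n\mathsf Q_4(K_2(g),K_2(g)),\qquad s=\frac{\log\ell}{4\pi}.$$
The series converges by Lemma 3.1.

**Lemma 3.2.** *We have $\mathsf Q_1(K_2(g))=0$, and*
$$\mathbf g\big(\mathsf Q_2(K_3(g))+\mathsf Q_3(K_2(g),K_2(g))\big)=s\big((\operatorname{tr}g)g-3g^2\big).\tag{3.3}$$

*Proof.* Put $\tilde\Gamma=\sigma*\Gamma*\sigma$ and $\Gamma_n=\sum_{i=1}^n\tilde\Gamma(\ell^i\cdot)$. These functions are smooth, radial and compactly supported. The Fourier transform of $\Gamma_n$ telescopes to $(\hat\sigma(\ell^{-n}p)^2-\hat\sigma(p)^2)/|p|^2$. Hence
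$$\int\partial_i\Gamma_n\,\partial_j\Gamma_n=s_n\delta_{ij},\qquad s_n=sn+O(1).\tag{3.4}$$

Consider the following polynomial in $t$:
$$\mathbb A_n=\sigma\big(t\mathcal B+t^2\mathcal B\Gamma_n\mathcal B+t^3\mathcal B\Gamma_n\mathcal B\Gamma_n\mathcal B\big)\sigma.$$
Wick contractions of adjacent noises vanish, because $\nabla\Gamma_n(0)=0$. So $\mathbb A_n$ is centred. The map $A\mapsto A'$ sends $\mathbb A_n$ to a copy of $\mathbb A_{n+1}$, up to terms of order $t^4$. Comparing means at order $t^2$ proves the first claim.

The cumulants of $\mathbb A_n$ have the form
$$\kappa_2=t^2K_2(g)+O_n(t^4),\qquad\kappa_3=t^4K_{3,n}+O_n(t^6),\qquad\kappa_4=O_n(t^6).$$
By (3.2), $K_{3,n+1}=\mathcal RK_{3,n}+\mathsf Q_4(K_2,K_2)$, so $K_{3,n}\to K_3(g)$. Let $\beta_n$ be the coefficient of $t^4$ in $\mathbf g(\kappa_2)$. By (3.2) again, $\beta_{n+1}-\beta_n$ converges to the left side of (3.3).

We compute $\beta_n$ directly. The quadratic part of the drift, before smoothing by $\sigma$, has $j$th component
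$$\sum_i\int b_i(x)\,\partial_i\Gamma_n(x-y)\,b_j(y)\,dy.$$
Its two pairings with a second copy contribute $s_n(\operatorname{tr}g)g$ and $-s_ng^2$. In the cubic part, only the contraction of the first and last noises survives. After integration over space it replaces the remaining noise $b$ by $-s_ngb$. Its two cross-covariances with the linear part therefore contribute $-2s_ng^2$.

Thus $\beta_n=s_n((\operatorname{tr}g)g-3g^2)$. Divide by $n$ and use (3.4). ∎

### 3.3 The induction

**Proposition 3.3.** *Let $\delta_0=\varepsilon^{1/6}$ and $0.9\,\delta_j\le\delta_{j+1}\le\delta_j$. Suppose $|g_j|\le\delta_j^2$ for all $j\le k$. Then at level $k$, with $\delta=\delta_k$ and a constant $K=K(\ell,\eta)$,*
$$\mathsf d_k\le K\delta,\qquad\|\kappa_2-K_2(g_k)\|\le\delta^{2.9},\qquad\|m_k\|\le\delta^{2.8},$$
$$\mathsf f_k\le\delta^{3.7},\qquad\|\kappa_4\|\le\delta^{4.6},\qquad\|\kappa_3-K_3(g_k)\|\le\delta^{4.5}.$$
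*Moreover,*
$$g_{k+1}=g_k+s\big((\operatorname{tr}g_k)g_k-3g_k^2\big)+O(\delta^{4.5}).\tag{3.5}$$

*Proof.* The six bounds hold at level $0$, by Lemma 2.1 and $A_0=0$. Assume them at level $k$. Then $|h_k|\le C\delta^{2.8}\le\eta$, so the construction continues. Also $\mathsf a_k\le C\delta$. For large $K$, (2.11) gives $\mathsf d_{k+1}\le0.9K\delta$.

Replacing $A_k$ by $A_k-m_k$ in the nonlinear terms of (2.12) costs $O(\delta^{3.8})$. Thus, in $L^{100}$ and for bounded $x$,
$$A_{k+1}=\mathcal R(m_k-h_k:\nabla^2)+(A_k-m_k)'+O(\delta^{3.7}).$$
By periodicity, bounded $x$ suffices for estimating cumulants. The error changes those of orders two to four by $O(\delta^{4.7})$. Terms of degree $n$ in (3.2) are $O(\delta^n)$, by Hölder's inequality.

The same expansion holds for the kernel defined by (2.3) with $\ell I$ in place of $T$. That kernel differs from $A_{k+1}$ by the linear change of variables $T/\ell$, which changes $\mathbf g$ by $O(|h_k|\delta^2)$. Hence (3.2) and Lemmas 3.1 and 3.2 give (3.5). In particular, $g_{k+1}-g_k=O(\delta^4)$.

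Now use (2.11), (3.2), and the same two lemmas. Each of the remaining five quantities is, at level $k+1$, at most one quarter of its previous value plus the following error:

| Quantity | Error | Main source |
|---|---|---|
| $\kappa_2-K_2(g)$ | $O(\delta^3)$ | terms of degree at least three |
| $m$ | $O(\delta^{2.9})$ | $\mathsf Q_1(\kappa_2-K_2(g))$ |
| $\mathsf f$ | $O(\delta^{3.8})$ | $\lvert h\rvert\,\mathsf d$ |
| $\kappa_4$ | $O(\delta^{4.7})$ | the error in $A_{k+1}$ |
| $\kappa_3-K_3(g)$ | $O(\delta^{4.6})$ | $\kappa_4$ |

Each error is smaller than the required bound by a positive power of $\delta$. Since $0.9^{4.6}>\frac12$, the induction closes for small $\varepsilon$. ∎

Let $\lambda_k\ge\mu_k\ge0$ be the eigenvalues of $g_k$. By (3.5) and Weyl's inequality,
$$\lambda_{k+1}=\lambda_k+s\lambda_k(\mu_k-2\lambda_k)+O(\delta_k^{4.5}),\qquad\mu_{k+1}=\mu_k+s\mu_k(\lambda_k-2\mu_k)+O(\delta_k^{4.5}).\tag{3.6}$$
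Until §7 we take
$$\delta_k^2=\frac2{s(k+k_0)},\qquad k_0=\frac2{s\,\varepsilon^{1/3}}.$$

**Corollary 3.4.** *The conclusions of Proposition 3.3 hold for all $k$. The sums $V_k=s\sum_{j<k}\operatorname{tr}g_j$ satisfy*
$$V_k\le2\log k+O(1),\qquad V_{2k}-V_k\le4.\tag{3.7}$$

*Proof.* We have $\lambda_{k+1}\le\lambda_k-s\lambda_k^2+O(\delta_k^{4.5})$, whereas $\delta_{k+1}^2\ge\delta_k^2-\frac s2\delta_k^4$. So $\lambda_k\le\delta_k^2$ by induction. This gives the first assertion and the second bound.

Next, $y_k=s\lambda_k$ satisfies $y_k\le2/k$ and $y_{k+1}\le y_k-y_k^2+O(k^{-9/4})$. The sequence $\bar y_k=k^{-1}+n^{1/4}k^{-5/4}$ satisfies $\bar y_n=2/n$ and
$$\bar y_{k+1}-\bar y_k+\bar y_k^2\ge\tfrac34n^{1/4}k^{-9/4}.$$
For a large fixed $n$, it follows that $y_k\le\bar y_k$ for all $k\ge n$. Since $s\operatorname{tr}g_k\le2y_k$, the first bound follows. ∎

In particular $\sum_{j\ge k}|h_j|=O(\delta_k^{0.8})$, so
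$$M_k/L_k=\Theta+O(\delta_k^{0.8})$$
for a deterministic matrix $\Theta$ close to $I$. **In §§4–6 we apply $\Theta^{-1}$ to the lattice and to the walk.** Discs in these fixed coordinates are written $\mathsf B(z,r)$. The level $k$ coordinate of $y$ is then $(I+O(\delta_k^{0.8}))\,y/L_k$.

## 4. Exit laws

Let $\tau_{\mathcal O}$ be the exit time from $\mathcal O$. Given $k$ and $z$, call $\mathcal O\subset\mathsf B(z,L_k)$ *admissible* if it is a disc, possibly with a closed disc of radius at least $\ell^{-3}L_k$ removed.

Let $\mathcal E_k(z)$ be the event that
$$|E_yH(X_{\tau_{\mathcal O}})-H(y)|\le\delta_k^{1/10}\max_{0\le i\le3}L_k^i\|\nabla^iH\|_\infty\tag{4.1}$$
for every admissible $\mathcal O$, every lattice point $y\in\mathcal O$, and every $H\in C^3(\mathbb R^2)$ that is harmonic in $\mathcal O$.

To handle the boundary we also need the cost of steering the walk. Define $W_k(z)$ by
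$$e^{-W_k(z)}=\inf_{y,y'\in\mathsf B(z,5L_k)}P_y\big(\text{hit }\overline{\mathsf B}(y',L_k)\text{ before leaving }\mathsf B(z,10L_k)\big),$$
where $y$ is a lattice point. Let $z_0,\dots,z_n$ be a nearest-neighbour path in the grid $\mathbb G_k=L_k\mathbb Z^2$. By the Markov property, a walk started in $\mathsf B(z_0,5L_k)$ reaches $\overline{\mathsf B}(z_n,L_k)$, while staying within $10L_k$ of the path, with probability at least $\exp(-\sum_iW_k(z_i))$.

**Lemma 4.1.** *For every environment,*
$$W_{k+1}(z)\le\frac C\ell\sum_{z'\in\mathbb G_k\cap\mathsf B(z,9L_{k+1})}W_k(z').$$

*Proof.* Use $L_k$ as the unit of length, and fix $y,y'\in\mathsf B(z,5\ell)$. Consider three families of subsets of $\mathbb G_k\cap\mathsf B(z,9\ell)$:

* square contours centred at the grid point nearest $y$, with half-side in $[\ell/2,\ell]$;
* horizontal grid lines within $\ell/4$ of $y$;
* vertical grid lines within $\ell/4$ of $y'$.

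Each family has at least $c\ell$ disjoint members. From each, choose the member with the smallest sum of $W_k$. The union of the three chosen sets is connected and meets $\mathsf B(y',\ell/2)$. With probability one, the walk from $y$ leaves the chosen square, and it is then within distance $1$ of a vertex of the contour. Steer it from there along the union. ∎

**Proposition 4.2.** *Fix a sufficiently large absolute constant $p_0$. For all $k,z$,*
$$\mathbb P(\mathcal E_k(z)^c)\le\delta_k^{10},\qquad\mathbb Ee^{p_0W_k(z)}\le C.$$

*Proof.* Write $\delta=\delta_k$. Let $n$ be minimal with $\Lambda:=\ell^n\ge\delta^{-1/4}$, and put $j=k-n$. For small $\varepsilon$ we have $n\ge5$ and $\delta_{j\vee0}\le2\delta$. We first deduce the bound on $\mathcal E_k$ from the bound on $W_j$. Normalize the maximum in (4.1) to be $1$.

*Case $j<0$.* Here $L_k\le C\varepsilon^{-3/8}$. Taylor's formula gives
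$$\mathscr LH=\tfrac14\Delta H+O(\delta^{0.8}L_k^{-2}).\tag{4.2}$$
Applied to a quadratic, this gives $E_y\tau_{\mathcal O}\le CL_k^2$. So (4.1) holds for every environment.

*Case $j\ge0$.* Let $c_1$ be a small absolute constant. Suppose that in $\mathsf B(z,2L_k)$ we have $D_j\le\delta^{0.9}$ everywhere and $W_j\le c_1\log\Lambda$ on the grid. This fails with probability $O(\Lambda^2\delta^{40}+\Lambda^{2-c_1p_0})$, which is at most $\delta^{10}$.

Work in level $j$ coordinates. Put $u(y)=E_yH(X_{\tau_{\mathcal O}})$, and let $\mathsf e$ be the maximum of $|u-H|$ over the lattice. From a point within $5R$ of $\partial\mathcal O$, steering shows that the walk leaves $\mathcal O$ before moving a distance $C$, with probability at least $\Lambda^{-1/2}$. At such points, the Markov property gives
$$|u-H|\le(1-\Lambda^{-1/2})\mathsf e+C/\Lambda.\tag{4.3}$$
On the set $\mathcal O'$ of points at distance more than $2R$ from $\mathcal O^c$,
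$$|U_j-u_j|\le2\delta^{0.9},\qquad|\Delta(u_j-H)|\le2\delta^{0.9}+O(\Lambda^{-2}\delta^{0.8}).$$
This set has diameter at most $3\Lambda$. The classical maximum principle and (4.3) give
$$\mathsf e\le(1-\Lambda^{-1/2})\mathsf e+O(\Lambda^{-1}+\Lambda^2\delta^{0.9}).$$
Hence $\mathsf e=O(\delta^{1/8})$, which proves (4.1).

*The bound on $W$.* On $\mathcal E_{k+1}(z)$ we have $W_k(z)\le t_0$ for an absolute constant $t_0$. To see this, apply (4.1) to a smooth extension of the corresponding Brownian hitting probability. We prove $\mathbb Ee^{p_0W_k}\le2e^{p_0t_0}$ by induction. For $k=0$ it holds because $\mathcal E_1$ is certain.

The grid $\mathbb G_{k-1}$ splits into $441$ classes, on each of which the variables $W_{k-1}$ are independent. By Hölder's inequality and the induction hypothesis, a sum over $C\ell^2$ grid points satisfies
$$\mathbb E\exp\Big(\frac{p_0}{441}\sum W_{k-1}\Big)\le C_\ell.\tag{4.4}$$
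For large $\ell$, Lemma 4.1 therefore gives $\mathbb Ee^{2p_0W_k}\le C_\ell$. The bound on $\mathcal E_{k+1}$ uses $W$ only at a level below $k$. By Cauchy–Schwarz,
$$\mathbb Ee^{p_0W_k}\le e^{p_0t_0}+C_\ell\delta_k^5\le2e^{p_0t_0}.\qquad∎$$

## 5. Exit times and the invariance principle

For $z\in\mathbb G_k$, let $\square_k(z)$ be the half-open square of side $L_k$ centred at $z$. Since $\ell$ is odd, each level $k+1$ square is a union of $\ell^2$ level $k$ squares, its *children*. Put
$$J_k(z)=L_k^{-2}\max_yE_y\#\{n<\tau_{\mathsf B(z,50L_k)}:X_n\in\square_k(z)\}.$$
By (4.2), $J_0\le10^4$.

**Lemma 5.1.** *If $\mathbb P(J_i(z)>10^4)\le\delta_i$ for all $z$ and all $i<k$, then $\|J_k(z)\|_{16}=O(1)$, uniformly in $k,z$.*

*Proof.* Let $1/\nu_i(z)$ be the smallest probability, over starting points outside $\mathsf B(z,50L_i)$, of leaving $\mathsf B(z,51L_{i+1})$ before hitting $\overline{\mathsf B}(z,L_i)$. On $\mathcal E_{i+2}(z)$ we have $\nu_i(z)\le C\log\ell$. In every environment, steering outwards bounds $\log\nu_i(z)$ by a sum of $C\ell^2$ variables $W_i$. By (4.4) and Cauchy–Schwarz, $\|\nu_i\|_{64}\le C\log\ell$.

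Counting excursions gives
$$J_{i+1}(z)\le\ell^{-2}\sum_{\text{children }z'}\nu_i(z')J_i(z').$$
Let $\iota_i(z')$ be the indicator that $J_i(z'')>10^4$ for some grid point with $60L_i\le|z''-z'|\le2L_{i+1}$. At most $C$ children have both $J_i>10^4$ and $\iota_i=0$. Hence
$$J_{i+1}(z)\le C\max_{z'}\nu_i(z')\big[1+(\ell^{-2}+\iota_i(z'))J_i(z')\big].$$
With $\Pi_i=(C\nu_i(\ell^{-2}+\iota_i))^{16}$, this gives
$$J_{i+1}(z)^{16}\le\sum_{z'}\big[(C\nu_i(z'))^{16}+\Pi_i(z')J_i(z')^{16}\big].\tag{5.1}$$
Since $\mathbb P(\iota_i=1)\le C\ell^2\delta_0$, we have $\|\Pi_i\|_2\le\frac12\ell^{-2}$.

Iterate (5.1) down to level $0$. Along a chain of nested squares, the factor at level $i$ depends only on the environment in $\mathsf B(z_i,51L_{i+1})\setminus\mathsf B(z_i,L_i)$. These annuli are disjoint when the levels differ by at least two. So the factors at even levels are independent, and so are those at odd levels. By Cauchy–Schwarz, the expectation of a product is at most the product of the $L^2$ norms. There are $\ell^{2n}$ chains of length $n$, and the resulting geometric series converges. ∎

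At level $k$, let $\psi^x$ be $L_k^{-2}$ times the mean exit time from $B(x,R)$, as a function of the starting point. Put
$$\Psi_k(x)=\max\psi^x,\qquad t_k(x)=-(\Delta+A_k)(\psi^x)_k(x),\qquad\theta_k=\langle\mathbb Et_k(x)\rangle_x.$$
The disc $B(x,R+1)$ meets at most four level $k+1$ squares. Therefore $[\![\Psi_k]\!]_{16}=O(\sup_z\|J_{k+1}(z)\|_{16})$.

If $\mathscr Lu=-L_k^{-2}$ in $B(x,R)$, then $u-\psi^x$ is $\omega$-harmonic there. With $o=\operatorname{osc}_{B(x,R+1)}U_k$, we have $\Psi_k(x)\le o$, and hence
$$|(\Delta+A_k)u_k+t_k|(x)\le2F_k(x)\,o,\qquad|U_k-u_k|(x)\le2D_k(x)\,o+\Psi_k(x).\tag{5.2}$$

**Lemma 5.2.** *Suppose the conclusion of Lemma 5.1 holds up to level $k+1$. Then for $i\le k$,*
$$\mathsf v_i:=\sup_x\|t_i(x)-\theta_i\|_2=O(\delta_i^{2.8}),\qquad\theta_i-\theta_{i-1}=O(\delta_i^{2.8}),$$
*where $\theta_i=4$ for $i<0$.*

*Proof.* At level $0$, the function $\psi^x+|\cdot-x|^2$ is within $C\varepsilon L_0$ of a bounded $\omega$-harmonic function. Lemma 2.1 gives $t_0=4+O(\varepsilon^{2/3})$.

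Apply (2.5) and (5.2) to $\ell^2$ times the level $i+1$ function $\psi^x$. This gives
$$t_{i+1}(x)=(SN_it_i)(T_ix)+O\big((D_*^3+F_*+|h_i|)\Psi_{i+1}(x)\big).$$
The formula also holds when $D_*>\eta$, since both sides are then $O(\Psi_{i+1}(x))$. The error is $O(\delta_i^{2.8})$ in $L^2$.

Because $A_i$ kills constants, $N_i\theta_i=\theta_i$. By finite range of dependence and (3.1),
$$\|S(t_i-\theta_i)(T_ix)\|_2\le C\mathsf v_i/\ell.$$
Since $\Gamma\in L^2$, the term $S(N_i-1)(t_i-\theta_i)(T_ix)$ is at most $O(D_*)\|t_i-\theta_i\|_{L^2(B(T_ix,8\ell))}$. Splitting according to whether $D_*\le\delta_i^{0.9}$ bounds its $L^2(\mathbb P)$ norm by $O(\delta_i^{0.9}\mathsf v_i+\delta_i^{10})$. Altogether,
$$\|t_{i+1}(x)-\theta_i\|_2\le\tfrac18\mathsf v_i+O(\delta_i^{2.8}).$$
Both claims follow by induction. ∎

**Proposition 5.3.** *With $j=j(k)$ as in Proposition 4.2, the following holds with probability at least $1-\delta_k^3$. For every disc $\mathcal O=\mathsf B(y_0,r)\subset\mathsf B(z,L_k)$ and every lattice point $y\in\mathcal O$,*
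$$\big|E_y\tau_{\mathcal O}-\tfrac14\theta_j(r^2-|y-y_0|^2)\big|\le\delta_k^{1/10}L_k^2.$$
*Moreover, $\theta_j$ converges to a limit $\theta=4+O(\delta_0^{0.8})$.*

*Proof.* If $j<0$, use (4.2). Otherwise we argue by induction on $k$. The statement at earlier levels gives $\mathbb P(J_i>10^4)\le\delta_i$ for $i\le k-2$. So Lemma 5.1 applies up to level $k-1$, and Lemma 5.2 applies up to level $k-2$.

Add two conditions to the good event in the proof of Proposition 4.2. Require that $\Psi_{j+1}\le\Lambda$ throughout $\mathsf B(z,2L_k)$, and that the mean square of $t_j-\theta_j$ over this disc is at most $\delta^2$. They fail with probability $O(\Lambda^{-14}+\delta^{3.6})=O(\delta^{3.5})$.

Repeat that proof with
$$H(y)=\tfrac14\theta_jL_k^{-2}(r^2-|y-y_0|^2),\qquad u(y)=E_y\big[H(X_{\tau_{\mathcal O}})+L_k^{-2}\tau_{\mathcal O}\big].$$
The time needed to move a bounded distance adds $O(\Lambda^{-2}\Psi_{j+1})=O(\Lambda^{-1})$ to (4.3). On $\mathcal O'$, (5.2) applied to $\Lambda^2u$ gives
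$$|U_j-u_j|=O\big(\delta^{0.9}(1+\mathsf e)+\Lambda^{-1}\big),\qquad|\Delta(u_j-H)|\le\Lambda^{-2}|t_j-\theta_j|+O\big(\delta^{0.9}(1+\mathsf e)\big).$$
The Dirichlet Green function of $\mathcal O'$, with one argument fixed, has $L^2$ norm at most $C\Lambda$. So the term containing $t_j-\theta_j$ contributes $O(\delta)$. We obtain
$$\mathsf e\le(1-\Lambda^{-1/2})\mathsf e+O(\delta^{1/4}+\delta^{0.4}\mathsf e),$$
and therefore $\mathsf e=O(\delta^{1/8})$. Since $H(X_{\tau_{\mathcal O}})=O(1/L_k)$, the induction is complete. Lemma 5.2 now holds at all levels and gives the limit. ∎

**Proof of Theorem 1(1).** Since $\sum\delta_k^3<\infty$, almost surely the events of Propositions 4.2 and 5.3 hold at $z=0$ for all large $k$. Fix such an environment and a small $a>0$. Let $\tau_0=0$, and let $\tau_{i+1}$ be the first time after $\tau_i$ at which the walk leaves $\mathsf B(X_{\tau_i},aL)$.

The following hold as $L\to\infty$, uniformly while $X_{\tau_i}/L$ stays bounded.

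* The conditional law of $(X_{\tau_{i+1}}-X_{\tau_i})/L$ converges to the uniform law on the circle of radius $a$. This follows by testing (4.1) with harmonic polynomials, cut off outside the disc.
* The variable $(\tau_{i+1}-\tau_i)/L^2$ has conditional mean $\theta a^2/4+o(1)$. Its conditional second moment is at most $Ca^4$, because $E_y\tau^2\le2(\max_{y'}E_{y'}\tau)^2$.

By Doob's inequality, for fixed $t$ the quantity $\max_{i\le t/a^2}|\tau_i/L^2-i\theta a^2/4|$ has $L^2$ norm at most $Ca\sqrt t+o(1)$. Between the times $\tau_i$, the rescaled walk moves by at most $a+o(1)$.

Let $L\to\infty$ and then $a\to0$. Donsker's theorem gives Brownian motion with covariance $(2/\theta)I$. In the original coordinates the covariance is $(2/\theta)\Theta\Theta^t$. ∎

The same proof applies to any starting points $y_L$ for which $y_L/L$ converges.

## 6. Recurrence

The law of the environment is now fixed, so $\delta_k\asymp k^{-1/2}$. In this section constants may depend on that law, and in almost sure statements also on $\omega$. By Borel–Cantelli, almost surely, on every fixed disc $B_r$,
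$$D_k\le\delta_k^{0.9}\quad\text{and}\quad F_k\le\delta_k^3\qquad\text{for all large }k.\tag{6.1}$$

### 6.1 The potential kernel

Let $G(r)$ be the expected number of visits to $0$ before leaving $\mathsf B(0,r)$. The function
$$y\mapsto G(r)\,P_y(\text{leave }\mathsf B(0,r)\text{ before visiting }0)$$
is nonnegative, vanishes at $0$, and solves $\mathscr Lu=1_{\{0\}}$ in the disc. By ellipticity it is locally bounded, uniformly in $r$. Let $u$ be a subsequential limit as $r\to\infty$. Then
$$\mathscr Lu=1_{\{0\}},\qquad G(r)=E_0u(X_{\tau_{\mathsf B(0,r)}}).$$

Let $u^+(r)$ and $u^-(r)$ be the maximum and minimum of $u$ on the circle of radius $r$. We have $u\le u^+(r)$ inside this circle and $u\ge u^-(r)$ outside it. Both inequalities follow from the maximum principle for the approximating functions. Put $\Omega(r)=u^+(2r)-u^-(r)$. This is positive for large $r$, since $G(3r/2)>G(r)$.

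**Lemma 6.1.** *Almost surely, as $r\to\infty$,*
$$\frac{u(r\,\cdot)-u^-(r)}{\Omega(r)}\longrightarrow\log_2|\cdot|,$$
*locally uniformly off the origin and in $L^1_{\rm loc}(\mathbb R^2)$.*

*Proof.* We first obtain Harnack's inequality on discs $\mathsf B(y,r)$ with $|y|=O(r)$, by the usual planar argument. Let $f\ge0$ be $\omega$-harmonic in $\mathsf B(y,3r)$. From its maximum lattice point in $\mathsf B(y,r)$, there is a lattice path to the outer boundary along which $f$ is at least that maximum. By the invariance principle, a walk started in $\mathsf B(y,r)$ encircles this disc before leaving $\mathsf B(y,2r)$, with probability at least $c$. On that event it hits the path. So $\min f\ge c\max f$ on the lattice points of $\mathsf B(y,r)$.

Apply this to $u-u^-(r)$ outside radius $r$, and to $u^+(2r)-u$ inside radius $2r$. The rescaled functions are then locally bounded off the origin. By (6.1), used at levels whose scale is a small fixed fraction of $r$, they are precompact there and all their limits are harmonic.

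Each limit is bounded above near $0$ and bounded below near infinity. By the theorems of Bôcher and Liouville, it has the form $a+a'\log|x|$. The normalization at radii $1$ and $2$ identifies it as $\log_2|x|$.

In particular $\Omega(2r)/\Omega(r)\to1$. Summing $u^-(2r')-u^-(r')\le\Omega(r')$ over dyadic scales bounds the rescaled functions by $C|x|^{-1/2}$ on $B_1$. Dominated convergence finishes the proof. ∎

Define the effective source and its charge by
$$f_k=1_{B_{R+1}}(\Delta+A_k)u_k,\qquad q_k=\int f_k.$$
By Lemma 6.1 and (6.1), $q_k\sim(2\pi/\log2)\,\Omega(L_k)$. Moreover $\|f_k\|_\infty=O(q_k)$, the oscillation of $u_k$ on any fixed disc is $O(q_k)$, and $u^-(L_{k+1})-u^-(L_k)\asymp q_k$. Thus, for some random $k_2$,
$$G(L_n)\asymp\sum_{k=k_2}^nq_k.\tag{6.2}$$

### 6.2 The recursion for the charge

Let $\mathcal Sf=\ell^2(Sf)(\ell\,\cdot)$. This map preserves integrals and fixes $\sigma$. On functions supported in $B_{R+1}$ with integral zero, it contracts the supremum norm by the factor $C/\ell\le\frac14$. Define $\phi_0=0$ and
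$$\xi_k=\int A_k\Gamma\sigma,\qquad\phi_{k+1}=\mathcal S\phi_k+\mathcal SA_k\Gamma\sigma-\xi_k\sigma,$$
$$\zeta_k=\int A_k\Gamma\phi_k+\int(A_k\Gamma)^2\sigma-\tfrac12\xi_k^2.$$
Here the final $\sigma$ is the function on which the operators act. Each $\phi_k$ has integral zero and is supported in $B_{R+1}$. Proposition 3.3 gives $\|\xi_k\|_8=O(k^{-1/2})$ and $\|\zeta_k\|_4=O(k^{-1})$.

**Lemma 6.2.** *Almost surely, $\log(q_{k+1}/q_k)=\xi_k+\zeta_k+O(\delta_k^{2.7})$.*

*Proof.* For $x\in B_{40\ell}\setminus B_{R+1}$, the function $u$ is $\omega$-harmonic in $B(x,R)$ with oscillation $O(q_k)$. Hence $\hat r=f_k+O(\delta_k^3q_k)$ on $B_{40\ell}$. By (2.5) and (6.1),
$$f_{k+1}=\mathcal SN_kf_k+O(\delta_k^{2.7}q_k),\tag{6.3}$$
with all terms supported in $B_{R+1}$.

Dividing by the integral and using the contraction gives $f_k/q_k=\sigma+O(\delta_k^{0.9})$. Insert this into (6.3). Then $f_k/q_k-\sigma$ satisfies the recursion for $\phi_k$ up to an error $O(\delta_k^{1.8})$. By contraction again,
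$$f_k/q_k=\sigma+\phi_k+O(\delta_k^{1.8}).$$
Now integrate (6.3) and take logarithms. ∎

Let $\mathcal F_{j,k}$ be generated by the environment in the level $k$ disc $B_R$, with the level $j$ disc $B_R$ removed. For $i\in\mathbb Z$ put
$$c_i=\tfrac12\int\nabla\tilde\Gamma\cdot\nabla[\tilde\Gamma(\ell^i\cdot)].$$
Then $c_i=c_{-i}=O(\ell^{-|i|})$. By (3.4), $\sum_ic_i=s$.

**Lemma 6.3.** *For $0\le i\le k/2$, each of $\xi_k,\zeta_k$ differs in $L^4$ from its conditional expectation given $\mathcal F_{k-i,k+1}$ by*
$$O(2^{-i}k^{-1/2}+k^{-1.85}).\tag{6.4}$$
*Moreover, for some $c>0$,*
$$\mathbb E(\xi_k+\zeta_k)=-\tfrac s2\operatorname{tr}g_k+O(k^{-1-c}),\tag{6.5}$$
$$\sum_{0\le i\le k^{1/3}}\big|\operatorname{Cov}(\xi_k,\xi_{k-i})-c_i\operatorname{tr}g_k\big|=O(k^{-1-c}).\tag{6.6}$$

*Proof.* Both variables depend only on the level $k+1$ disc $B_R$. Resample the environment in the level $k-i$ disc $B_R$. For $j\ge k-i$, the kernel $A_j(x,\cdot)$ changes only for $|x|\le2R$. Let $\mathsf r_j$ be the supremum of this change.

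Since the change has bounded support and kills constants, the linear part of (2.3) contracts it by $C/\ell$. By (2.4),
$$\mathsf r_{j+1}\le(C/\ell+C_\ell D_*)\mathsf r_j+O(F_*+D_*^4)\le\tfrac14\mathsf r_j+O(F_*+D_*^4).$$
Here the stars denote suprema over $B_{60\ell}$ and over both environments. Thus
$$\|\mathsf r_j\|_{100}=O(4^{-(j-k+i)}\delta_k+\delta_k^{3.7})\qquad(k-i\le j\le k).$$
Inserting this into the contracting recursion for $\phi$ proves (6.4).

Let $n=\lfloor c'\log k\rfloor$, with $c'$ small. The variable $\xi_{k-i}$ is independent of $\mathcal F_{k-i+1,k+1}$. So (6.4) bounds the terms $i>n$ in (6.6). Also, up to $O(2^{-n}\delta_k)$ in $L^2$,
$$\phi_k=\sum_{i=1}^n\big(\mathcal S^iA_{k-i}\Gamma\sigma-\xi_{k-i}\sigma\big).\tag{6.7}$$

Iterating (2.12) gives, in $L^2$ and for $|x|\le10\ell$,
$$A_{k-i}=\mathcal R^{n-i}A_{k-n}+O(C^n\delta_k^2),\qquad0\le i\le n.$$
The second moments of $A_{k-n}$ are $K_2(g_k)+O(\delta_k^{2.9})$. For small $c'$, we may therefore compute all joint second moments of these kernels, up to $O(\delta_k^{2.8})$, with $A_{k-n}$ replaced by the Gaussian kernel of covariance $K_2(g_k)$. Also $\mathbb E\xi_{k-i}=O(\delta_k^{2.8})$.

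In this Gaussian model, let $b$ be the noise in level $k$ units. Then
$$\xi_{k-i}=\int b\cdot\nabla[\tilde\Gamma(\ell^i\cdot)],$$
so $\mathbb E\xi_k\xi_{k-i}=c_i\operatorname{tr}g_k$. This proves (6.6).

For $i\ge0$, the function $\mathcal S^iA_{k-i}\Gamma\sigma$ has the form $\sigma*(b\cdot\psi)$ with $\psi$ deterministic. Applying $\int A_k\Gamma$ to it gives
$$\iint\big(b(x)\cdot\nabla\tilde\Gamma(x-y)\big)\big(b(y)\cdot\psi(y)\big)\,dx\,dy,$$
which has mean zero because $\nabla\tilde\Gamma(0)=0$. By (6.7), what remains of $\mathbb E\zeta_k$ is $-(\frac12c_0+\sum_{i=1}^nc_i)\operatorname{tr}g_k$. This proves (6.5). ∎

**Proposition 6.4.** *On an enlarged probability space there is a standard Brownian motion $\mathcal W$ such that, almost surely,*
$$\log q_k=\mathcal W(V_k+O(1))-\tfrac12V_k+O(1).\tag{6.8}$$

*Proof.* Let $n_k=\lceil2\log_2k\rceil$. Let $\Xi_k$ be the conditional expectation of $\xi_k+\zeta_k$ given $\mathcal F_{k-n_k,k+1}$, minus its mean. The errors in Lemma 6.2, (6.4) and (6.5) are summable. Therefore
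$$\log q_k=\sum_{j<k}\Xi_j-\tfrac12V_k+O(1),$$
where the sum starts at a large fixed index.

Cut the indices into blocks $[a_i,a_{i+1})$ with $a_{i+1}=a_i+\lceil a_i^{1/4}\rceil$. Then $a_i\asymp i^{4/3}$. By (6.1), the variation of $\log q_k$ within a block tends to zero.

Consider the sum of $\Xi_j$ over the first $2n_{a_i}$ indices of block $i$. For large $i$ these sums are independent and centred. Their variances are $O(a_i^{-1}\log^2a_i)$, which is summable. So their series converges almost surely.

Let $Z_i$ be the sum over the rest of block $i$. It is $\mathcal F_{a_i,a_{i+1}}$-measurable, so the $Z_i$ are independent. By (6.6) and the moment bounds on $\xi$ and $\zeta$,
$$\mathbb EZ_i^2=V_{a_{i+1}}-V_{a_i}+O(a_i^{-3/4-c}),\qquad\mathbb EZ_i^4=O(a_i^{-1}).$$
Both $O$-terms are summable in $i$.

By Skorokhod embedding, the partial sums of the $Z_i$ are the values of a Brownian motion at stopping times with independent increments. The $i$th increment has mean $\mathbb EZ_i^2$ and second moment at most $C\,\mathbb EZ_i^4$. Hence these stopping times differ from $V_{a_i}$ by an almost surely convergent sequence. ∎

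**Proof of Theorem 1(2).** By (6.2), it suffices to show that $\sum q_k=\infty$. If $V_k$ is bounded, then (6.8) gives $q_k\asymp1$.

Otherwise $V_k\to\infty$, with increments tending to zero. Almost surely, Brownian motion is nonnegative on arbitrarily long intervals, arbitrarily far out. By (3.7) and (6.8), there is then a random $c>0$ such that, for infinitely many $k$,
$$q_j\ge c/j\qquad\text{for all }j\in[k,2k].$$
Thus $\sum q_k=\infty$. ∎

## 7. Proof of Theorem 2

We show that
$$V_k=\gamma\log k+O(1),\qquad\text{where }\gamma=0,\ \tfrac12,\ 2\ \text{ for }\operatorname{rank}\mathsf C=0,\ 1,\ 2.\tag{7.1}$$
We return to the original lattice. In Steps 1–3, constants are again uniform in $\varepsilon$.

**Step 1: degenerate directions.** If $v\in\ker\mathsf C$, then $z\mapsto v\cdot z$ is $\omega$-harmonic. Smoothing preserves linear functions, so the corresponding component of the effective drift is at most $CF_k$. Hence at least $\dim\ker\mathsf C$ eigenvalues of $g_k$ are $O(\delta_k^{7.4})$. These are summable.

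**Step 2: the first scales.** Put $\alpha=\varepsilon^{2/3}$ and $n_1=\lceil20\log(1/\varepsilon)\rceil$. We claim that, for unit vectors $v$ and $1\le k\le n_1$,
$$\sqrt{v\cdot g_kv}=4\sqrt{v\cdot\mathsf Cv}+O(\varepsilon^{5/4}).\tag{7.2}$$

By Lemma 2.1, (2.3), (2.8) and (2.9), every environment satisfies
$$D_1=O(\alpha),\qquad F_1=O(\alpha^2),\qquad A_1=\mathcal R\hat A_0+O(\alpha^2).$$
Take $\phi(x)=v\cdot x$ at level $0$, and put $\psi=Q_x\phi-\phi$. Then $\mathscr L\psi=-v\cdot b_\omega/L_0$ in $B(x,R)$, so $|\psi|\le C\varepsilon L_0$. By (2.6), in the interior,
$$\Delta_1\psi=-4\,v\cdot b_\omega/L_0+O(\varepsilon^2).$$
The operator $\Delta_1$ commutes with interpolation and smoothing. On the smoothed function $\psi_0$, replacing $L_0^2\Delta_1$ by $\Delta$ costs $O(\varepsilon/L_0)$. Therefore
$$\hat A_0\phi=4L_0\,(v\cdot b_\omega)_0+O(\alpha^2).$$
The main term has variance $16\,v\cdot\mathsf Cv$ per unit area. On local periodic random fields, the square root of the variance per unit area is a seminorm, bounded by $C$ times the largest pointwise $L^2$ norm. This proves (7.2) for $k=1$.

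Next we show, by induction for $1\le k\le n_1$, that
$$\mathsf a_k\le\alpha^{0.99},\qquad\mathsf d_k\le\alpha^{0.98},\qquad\mathsf f_k\le\alpha^{1.9}.$$
The last two bounds propagate by (2.11). By (2.12),
$$A_{k+1}=\mathcal R(A_k-h_k:\nabla^2)+O(\alpha^{1.9}).\tag{7.3}$$
Lemma 3.1 then shows that $m_k$ contracts up to an error $O(\alpha^{1.9})$, that $\kappa_2-K_2(g_k)$ contracts up to an error $O(\alpha^{2.8})$, and that $g_{k+1}-g_k=O(\alpha^{2.8})$. So $\mathsf a_{k+1}=O(\alpha)$, which completes the induction.

By (7.3) and the seminorm property, $\sqrt{v\cdot g_kv}$ changes by $O(\alpha^{1.9})$ at each step. Since $n_1\alpha^{1.9}\le\varepsilon^{5/4}$, the claim (7.2) follows.

**Step 3: nondegenerate directions.** We have $|\mathsf C|\le8\varepsilon^2$, so (7.2) gives $|g_k|\le200\varepsilon^2$ for $k\le n_1$. Define
$$\tilde\delta_k=\max\Big\{0.9^k\varepsilon^{1/6},\ \sqrt{\tfrac2{s(k+k_1)}}\Big\},\qquad\text{where }\frac2{sk_1}=400\varepsilon^2.$$
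For $k\le n_1$ we have $|g_k|\le\tilde\delta_k^2$. For $k\ge n_1$ the second entry of the maximum is the larger one, and the induction in Corollary 3.4 keeps $|g_k|\le\tilde\delta_k^2$. The kernels do not depend on the choice of majorant, so (3.6) holds with $\tilde\delta_k$.

In particular, each of the two eigenvalue sequences satisfies
$$x_{k+1}\ge x_k-2sx_k^2-O(\tilde\delta_k^{4.5}).$$
For $k\ge n_1$, the sequence $\varepsilon^{0.3}\tilde\delta_k^2$ is a subsolution. Indeed, it decreases by at least $\frac s3\varepsilon^{0.3}\tilde\delta_k^4$ per step, while the two loss terms are $O(\varepsilon^{0.5}\tilde\delta_k^4)$. By (7.2) and the hypothesis on $\mathsf C$, the largest $\operatorname{rank}\mathsf C$ eigenvalues lie above this subsolution at $k=n_1$. For fixed $\varepsilon$, these eigenvalues are therefore of exact order $1/k$.

**Step 4: conclusion.** In rank two, take logarithms in (3.6) and add the two equations:
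$$\log\frac{\lambda_{k+1}\mu_{k+1}}{\lambda_k\mu_k}=-s\operatorname{tr}g_k+O(k^{-5/4}).$$
So $V_k=-\log(\lambda_k\mu_k)+O(1)=2\log k+O(1)$. In rank one, $\mu_k$ is summable, and the first equation gives $V_k=-\frac12\log\lambda_k+O(1)=\frac12\log k+O(1)$. In rank zero, $V_k$ is bounded by Step 1. This proves (7.1).

Now combine (6.2), (6.8) and (7.1). Almost surely,
$$G(L_n)\asymp\sum_{k\le n}k^{-\gamma/2}\exp\mathcal W(\gamma\log k+O(1)).$$
For $\gamma=0$ the sum is of order $n$. For $\gamma=\frac12$ it is $n^{3/4+o(1)}$.

For $\gamma=2$, group the terms into dyadic blocks. On intervals of bounded length inside $[0,t]$, the oscillation of $\mathcal W$ is almost surely $O(\sqrt{\log t})$. Hence
$$\log G(L_n)=\max_{t\le2\log n}\mathcal W(t)+O(\log\log n).$$
By the reflection principle, this maximum has the law of $\sqrt{2\log n}\,|\mathcal N|$.

Finally, if $L_n\le L<L_{n+1}$, then $G(L_{n-1})\le G_L\le G(L_{n+2})$ and $n\asymp\log L$. All three assertions follow. ∎

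## References

1. M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).
2. E. Baur, Long-time behavior of random walks in random environment, arXiv:1309.3419.
3. E. Baur, An invariance principle for a class of non-ballistic random walks in random environment, *Probab. Theory Related Fields* 166 (2016).
4. E. Baur and E. Bolthausen, Exit laws from large balls of (an)isotropic random walks in random environment, *Ann. Probab.* 43 (2015).
5. E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, *Probab. Theory Related Fields* 138 (2007).
6. J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, *Comm. Math. Phys.* 142 (1991).
7. D. Brydges, G. Guadagni and P. K. Mitter, Finite range decomposition of Gaussian processes, *J. Stat. Phys.* 115 (2004).
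8. B. Derrida and J. M. Luck, Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension, *Phys. Rev. B* 28 (1983).
9. D. S. Fisher, Random walks in random environments, *Phys. Rev. A* 30 (1984).
10. S. A. Kalikow, Generalized random walk in a random environment, *Ann. Probab.* 9 (1981).
11. G. F. Lawler, Weak convergence of a random walk in a random environment, *Comm. Math. Phys.* 87 (1982).
12. OpenAI, *A directional zero–one law under strict ellipticity* and *Directional transience implies ballisticity*, preprints (2026), github.com/openai/math.
13. Ya. G. Sinai, The limiting behavior of a one-dimensional random walk in a random medium, *Theory Probab. Appl.* 27 (1982).
14. A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, *Invent. Math.* 164 (2006).
15. O. Zeitouni, Random walks in random environment, *Lecture Notes in Math.* 1837, Springer (2004).
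16. M. Zerner and F. Merkl, A zero-one law for planar random walks in random environment, *Ann. Probab.* 29 (2001).
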